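# The cost of a systematic scan: sharp bounds for Gibbs samplers with dense interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gibbs samplers are usually run in a fixed order, while their sharp theory concerns updates in random order. For dense models, the known comparison between the two loses a factor $n^2$, where $n$ is the number of coordinates. We show that for pairwise spin systems with bounded interaction norm the loss is $O(\log^2 n)$, and that this is optimal. For the Sherrington–Kirkpatrick model with $\beta<1/2$, every scan order mixes in $O(\log n)$ sweeps. For Ising models under the spectral condition, the worst-case mixing time is $\Theta(\log^3 n)$ sweeps. The proof writes a sweep as a noising step followed by a denoising step, and then discards the denoising. We also find the sharp entropy contraction rate, of order $1/(\kappa^2\log^2 n)$ per sweep, for log-concave targets with condition number $\kappa$.

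## 1. Introduction

Let $\pi$ be a probability measure on a product of $n\ge2$ spaces, and let $P_i$ resample coordinate $i$ from its conditional law. *Glauber dynamics* is the kernel $\frac1n\sum_iP_i$. The *systematic scan* is
$$P=P_1P_2\cdots P_n ,$$
and one application of $P$ is a *sweep*. Coordinates are always labelled in scan order.

For $0<\varepsilon<1/2$, let $t_{\rm mix}(\varepsilon)$ be the worst-start total variation mixing time of $P$, counted in sweeps. We write $\|\cdot\|$ for the Euclidean operator norm and $\ell_n=\lceil\log_2n\rceil$. The letters $c,C$ denote positive absolute constants, and subscripts indicate further dependence.

### 1.1 The problem and previous results

Does fast mixing of Glauber dynamics imply comparably fast mixing of the scan? The question goes back to Diaconis [7] and Levin and Peres [13]. Without assumptions the answer is no [10, 18]. To my knowledge, the best positive results are the following.

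* **General targets.** Gaitonde and Mossel [8] show that if one Glauber step has spectral gap $\gamma/n$, then a sweep contracts variance at rate $c\gamma/n^2$. This is sharp in general.
* **Bounded degree.** Blanca and Rafid [5] call it "important and largely open" whether the conditions that give optimal Glauber mixing also do so for the scan. They show that approximate tensorization of entropy, together with marginal and connectivity assumptions, gives $O(\log n)$ sweeps. Their constant is exponential in the interaction degree $\Delta$. Their variance rate is $1/(1+\Delta^2/\gamma)$.
* **Dense models.** Polylogarithmic bounds are known under Dobrushin-type conditions [23], and for special models such as the mean-field Potts model [24]. For the Sherrington–Kirkpatrick (SK) model, the Dobrushin-type conditions fail at every fixed $\beta>0$. There [5, 8] give $O(n^3)$ sweeps for $\beta<1/2$, whereas Glauber dynamics needs only $O(n\log n)$ single updates [22].
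* **Log-concave targets.** Ascolani, Lavenant and Zanella [3] prove the sharp entropy rate $1/(\kappa n)$ per random update. They leave the systematic scan untreated and expect it to be worse. Combining [3] with [8] gives an $L^2$ rate of $c/(\kappa n^2)$ per sweep. The conductance bounds of [9] also lose at least a factor quadratic in the dimension.

### 1.2 New results

Consider a pairwise spin system on $[q]^n$,
$$\pi(x)\propto\exp\Big(\sum_{i<j}J_{ij}(x_i,x_j)+\sum_ih_i(x_i)\Big),$$
with arbitrary real interactions and fields. Set $J_{ji}=J_{ij}^\top$ and $J_{ii}=0$, so that $J$ is a symmetric $nq\times nq$ matrix. Let $T$ be its strictly upper block-triangular part, and put
$$b_{ij}=\max_{a,a'}|J_{ij}(a,a')|,\qquad \sigma^2=\max_i\sum_jb_{ij}^2,\qquad \tau=\|T\|.$$
We have $\sigma\le\sqrt q\,\|J\|$, and $\tau\le\ell_n\|J\|$ by Lemma 5 below.

Let $\mathcal E(f,g)=\sum_i\langle f,(I-P_i)g\rangle_\pi$. Let $\gamma$ and $\alpha$ be the best constants in
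$$\gamma\operatorname{Var}_\pi f\le\mathcal E(f,f),\qquad \alpha\operatorname{Ent}_\pi f\le\mathcal E(f,\log f).$$
These are $n$ times the spectral gap and $n$ times the modified log-Sobolev constant of Glauber dynamics.

**Theorem 1.** *There is $K\le C(q,\sigma)(1+\tau^2)$, with $C(q,\sigma)$ increasing in $\sigma$, such that for every function $f$ and every law $\nu$,*
$$\operatorname{Var}_\pi(Pf)\le\frac{K}{K+\gamma}\operatorname{Var}_\pi f,\qquad \mathrm{KL}(\nu P\,\|\,\pi)\le\frac K{K+\alpha}\mathrm{KL}(\nu\,\|\,\pi).$$
*Moreover,*
$$t_{\rm mix}(\varepsilon)\le1+\Big\lceil\Big(1+\frac K\alpha\Big)\log\Big(1+\frac{q^2\tau^2n}{\varepsilon^2}\Big)\Big\rceil .$$

There is no assumption on degrees, marginals or signs, and $\sigma$ and $\tau$ need not be small. An explicit $K$ is given in (6).

An *Ising model* is a measure $\pi(x)\propto\exp(\frac12x^\top Ax+h\cdot x)$ on $\{\pm1\}^n$, with $A$ symmetric and of zero diagonal. Its *spectral width* is $\lambda_{\max}(A)-\lambda_{\min}(A)$. In the SK model, the entries $A_{ij}$ with $i<j$ are independent $N(0,\beta^2/n)$.

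**Corollary 2.**

(a) *For the SK model with fixed $\beta<1/2$, with probability $1-o(1)$,*
$$t_{\rm mix}(\varepsilon)\le C_\beta\log(n/\varepsilon)$$
*simultaneously for all fields $h$ and all $n!$ scan orders. For any fixed $\beta$ and $H$, the same holds with a constant $C_{\beta,H}$ for all fields satisfying $\min_ih_i\ge C(1+\beta\sqrt{\log(1+\beta)})$ and $\frac1n\sum_ih_i\le H$.*

(b) *Every Ising model of spectral width at most $\delta<1$ satisfies*
$$t_{\rm mix}(\varepsilon)\le C(1-\delta)^{-1}\log^2n\,\log(n/\varepsilon).$$

(c) *If $\max_i\sum_jb_{ij}\le w$, then $K\le C_{q,w}$, whatever the degree.*

Next let $\pi\propto e^{-U}$ on $\mathbb R^d=\mathbb R^{d_1}\times\dots\times\mathbb R^{d_n}$. Assume that $U$ is $\mu$-strongly convex with $L$-Lipschitz gradient. Let $x^*$ be its minimizer and $\kappa=L/\mu$.

**Theorem 3.** *Put $\Gamma=\frac14(\kappa-1)^2\ell_n^2$. For every law $\nu$,*
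$$\mathrm{KL}(\nu P\,\|\,\pi)\le\frac{\Gamma}{1+\Gamma}\,\mathrm{KL}(\nu\,\|\,\pi).$$
*For every $x$ we also have $\mathrm{KL}(P(x,\cdot)\,\|\,\pi)\le n\kappa^2(d+\mu|x-x^*|^2)$.*

The logarithms in these bounds are necessary.

**Theorem 4.**

(a) *Fix $\delta\in(0,1)$. For all large $n$ there is a zero-field Ising model of spectral width at most $\delta$ with $t_{\rm mix}(1/4)\ge c\,\delta^2\log^3n$.*

(b) *For all large $n$ and all $2\le\kappa\le\sqrt n$, there is a Gaussian law on $\mathbb R^n$ with condition number $\kappa$ such that, for every $t\ge1$,*
$$\sup_\nu\frac{\mathrm{KL}(\nu P^t\,\|\,\pi)}{\mathrm{KL}(\nu\,\|\,\pi)}\ge\Big(1-\frac C{\kappa^2\log^2n}\Big)^t .$$

Hence the worst-case mixing time under the spectral condition is $\Theta_\delta(\log^3n)$ sweeps, and the exponent of $\tau$ in Theorem 1 cannot be lowered. Glauber dynamics mixes in $O(n\log n)$ updates on the models in (a) [2]. So the scan can be slower by a factor $\log^2n$ at arbitrarily high fixed temperature.

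### 1.3 Method and credit

The starting point is Oberdörster's analysis of the proximal sampler [15]. That kernel is an explicit noising step followed by an intractable denoising step. By data processing, its dependence on the starting point is controlled by the noising step alone. This gives local Dobrushin contraction and a warm start after one transition.

We show that a sweep of a pairwise spin system has the same structure. In the Ising case it reads
$$W_k=\sum_{j>k}A_{kj}x_j+(\text{independent logistic noise}),\qquad y_k=\operatorname{sign}\Big(W_k+h_k+\sum_{j<k}A_{kj}y_j\Big).$$
All the sequential dependence lies in the second step, which does not see $x$. A total variation bound for one pair of starting points is too weak here. We instead bound the differences between $x$ and all its neighbours at once.

Several ingredients come from elsewhere. Bounding a local functional of $Pf$ by the decrease over one sweep is also the outer scheme of [5]. Controlling lower deviations of convex functions by transport is a standard idea; see [6, 20]. The proof of Theorem 3 replaces the factorization by a transport argument and borrows the use of triangular maps from [3].

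For Gaussian targets, the mean of the scan follows the Gauss–Seidel iteration [19]. The role of triangular truncation for quadratic objectives is classical [16, 25]. Oswald [16] showed that a logarithmic loss occurs there, and Sun and Ye [21] found a polynomial gap between cyclic and random orders. Theorem 4(b) is a refinement of those examples.

## 2. Nonlinear triangular truncation

Partition $[n]$ into *level-$r$ intervals* $[n]\cap(j2^r,(j+1)2^r]$. Call two nonempty level-$r$ intervals $I<I'$ *siblings* if their union is a level-$(r+1)$ interval.

The next lemma is the Rademacher–Menshov argument. For linear maps it is the classical triangular truncation bound [12], but linearity is not needed.

**Lemma 5.** *Let $F=(F_1,\dots,F_n)$ be an $M$-Lipschitz map from $\mathbb R^{d_1}\times\dots\times\mathbb R^{d_n}$ to itself. Given $x,y$, put $z^i=(y_1,\dots,y_i,x_{i+1},\dots,x_n)$. Then*
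$$\sum_{i=1}^n|F_i(y)-F_i(z^i)|^2\le M^2\ell_n^2\,|x-y|^2 .$$

*Proof.* Let $i_r$ be the largest element of the level-$r$ interval containing $i$. Then $i_0=i$ and $i_{\ell_n}=n$, so
$$F_i(y)-F_i(z^i)=\sum_{r=0}^{\ell_n-1}D^r_i,\qquad D^r_i=F_i(z^{i_{r+1}})-F_i(z^{i_r}).$$
The term $D_i^r$ vanishes unless $i\in I$ for some level-$r$ siblings $I<I'$. In that case $i_r=\max I$ and $i_{r+1}=\max I'$ for every $i\in I$. Hence
$$\sum_{i\in I}|D_i^r|^2\le|F(z^{\max I'})-F(z^{\max I})|^2\le M^2|x_{I'}-y_{I'}|^2 .$$
Summing over sibling pairs gives $|D^r|\le M|x-y|$. The triangle inequality over $r$ finishes the proof. ∎

Taking $F=J$ and $y=0$ gives $\tau\le\ell_n\|J\|$.

## 3. Proof of Theorem 1

### 3.1 A sweep is noising followed by denoising

Let $\Sigma$ be the open probability simplex in $\mathbb R^q$. For a positive vector $w$, write $[w]=w/\sum_aw_a$. Products and exponentials of vectors are taken entrywise.

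Let $E\in\mathbb R^q$ have independent $\mathrm{Exp}(1)$ entries. For $u\in\mathbb R^q$, let $N_u$ be the law of $[Ee^{-u}]$. Then $N_0$ is uniform on $\Sigma$. The vector $Ee^{-u}$ has density $e^{\sum_au_a}e^{-\langle w,e^u\rangle}$. Writing $w=rs$ with $s\in\Sigma$ and integrating against $r^{q-1}dr$ gives
$$\frac{dN_u}{dN_0}(s)=\varphi_u(s):=\frac{e^{\sum_au_a}}{\langle s,e^u\rangle^q}.\tag{1}$$

Put $u_k(x)=\sum_{j>k}J_{kj}(\cdot,x_j)\in\mathbb R^q$, and consider the following two steps.

* *Noising.* Draw $W_k\sim N_{u_k(x)}$ independently for $k=1,\dots,n$.
* *Denoising.* For $k=1,\dots,n$ in turn, let $y_k$ be the spin $a$ that minimizes $W_{k,a}\exp\big(-h_k(a)-\sum_{j<k}J_{kj}(a,y_j)\big)$.

Among independent exponential variables, each is the smallest with probability proportional to its rate. So, given $y_{<k}$, the spin $y_k$ has law $\pi(\cdot\mid y_{<k},x_{>k})$. Therefore $y\sim P(x,\cdot)$, and the map $W\mapsto y$ does not depend on $x$.

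Now fix $x$ and let $p=N_0^{\otimes n}$. The map $s_k\mapsto[s_ke^{-u_k(x)}]$ sends $N_\theta$ to $N_{u_k(x)+\theta}$. Composing these maps with the denoising map gives $\Phi:\Sigma^n\to[q]^n$ such that, for **every** configuration $v$,
$$P(v,\cdot)=\Phi_\#(L_v\,p),\qquad L_v(s)=\prod_k\varphi_{\theta_{k,v}}(s_k),\qquad\theta_{k,v}=u_k(v)-u_k(x).\tag{2}$$
Here $L_x=1$. We use no other property of $\Phi$. By (1), each $L_v$ is log-convex, hence **convex**, on $\Sigma^n$.

We need two facts about the noise. First, $\log\varphi_\theta$ takes values in an interval of length $q\operatorname{osc}\theta$, where $\operatorname{osc}\theta=\max\theta-\min\theta$. Also $\int\varphi_\theta\,dN_0=1$, so $\int\log\varphi_\theta\,dN_0\le0$. Hoeffding's lemma, with exponents $1$ and $2$, gives
$$-\int\log\varphi_\theta\,dN_0\le\frac{q^2(\operatorname{osc}\theta)^2}8,\qquad\int\varphi_\theta^2\,dN_0\le\exp\frac{q^2(\operatorname{osc}\theta)^2}2.\tag{3}$$

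Second, take gradients within the affine hull of $\Sigma^n$. For every smooth function $S$ and every law $\rho$ on $\Sigma^n$,
$$\operatorname{Var}_pS\le2\int|\nabla S|^2dp,\qquad W_2(\rho,p)^2\le4\,\mathrm{KL}(\rho\,\|\,p).\tag{4}$$
To see this, note that the law proportional to $e^{-|s|^2/2}$ on the convex set $\Sigma$ has log-Sobolev constant at most $1$, by Bakry–Émery. By Holley–Stroock, $N_0$ has constant at most $e^{1/2}<2$. This tensorizes, and it implies both inequalities in (4) [4, 17].

### 3.2 A warm start in one sweep

Let $\hat x\in\{0,1\}^{nq}$ be the indicator vector of $x$, so that $(u_k(x))_k=T\hat x$. Data processing, (3) and the bound $(\operatorname{osc}\theta)^2\le2|\theta|^2$ give
$$\mathrm{KL}(P(x,\cdot)\,\|\,P(v,\cdot))\le-\int\log L_v\,dp\le\frac{q^2}4|T(\hat v-\hat x)|^2\le\frac{q^2\tau^2n}2 .$$
Averaging over $v\sim\pi$ and using convexity of KL,
$$\mathrm{KL}(P(x,\cdot)\,\|\,\pi)\le q^2\tau^2n/2.\tag{5}$$

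### 3.3 All neighbours at once

From now on $v$ ranges over the neighbours of $x$, that is, the configurations that differ from $x$ at exactly one site. Define
$$B=q\big(\sqrt q\,\tau+8q\sigma^2e^{4\sigma}\big),\qquad\Lambda=B^2e^{8q^2\sigma^2},\qquad K=4(3+4q^2\sigma^2)\Lambda.\tag{6}$$

**Lemma 6.** *For each neighbour $v$ we have $-\int\log L_v\,dp\le2q^2\sigma^2$. For every real vector $\xi=(\xi_v)$,*
$$\sup_{s\in\Sigma^n}\Big|\sum_v\xi_v\nabla\log L_v(s)\Big|\le B|\xi|,\qquad\int\Big|\nabla\sum_v\xi_vL_v\Big|^2dp\le\Lambda|\xi|^2.\tag{7}$$

*Proof.* If $v$ differs from $x$ at site $i$, then
$$\theta_{k,v}(a)=\mathbf 1_{k<i}\big(J_{ki}(a,v_i)-J_{ki}(a,x_i)\big),$$
so $\operatorname{osc}\theta_{k,v}\le4b_{ki}\le4\sigma$. Now (3) gives the first claim, and also $\int L_v^2\,dp\le e^{8q^2\sigma^2}$.

Let $\Theta$ be the matrix with entries $\theta_{k,v}(a)$, with rows indexed by $(k,a)$ and columns by $v$. Then $\Theta=TD$, where $D$ has columns $\hat v-\hat x$. The matrix $D^\top D$ is block diagonal, with blocks $I+\mathbf 1\mathbf 1^\top$ of size $q-1$. Hence $\|\Theta\|\le\sqrt q\,\tau$.

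Fix $s$ and put $m_{k,v}=\log\langle s_k,e^{\theta_{k,v}}\rangle$. This number lies between the smallest and largest entries of $\theta_{k,v}$. By (1), $\nabla_{s_k}\log L_v$ is the orthogonal projection onto $\mathbf 1^\perp$ of the vector $-q\,e^{\theta_{k,v}-m_{k,v}}$. Taylor's formula gives
$$e^{\theta_{k,v}(a)-m_{k,v}}=(1-m_{k,v})+\theta_{k,v}(a)+R_{(k,a),v},\qquad0\le R_{(k,a),v}\le8b_{ki}^2e^{4\sigma}.$$
The first term does not depend on $a$, so the projection removes it. Every row sum and every column sum of $R$ is at most $8q\sigma^2e^{4\sigma}$. By the Schur test, so is $\|R\|$. Therefore
$$\Big|\sum_v\xi_v\nabla\log L_v(s)\Big|\le q\,|(\Theta+R)\xi|\le B|\xi|.$$

For the second bound in (7), apply this at each $s$ to the vector $(\xi_vL_v(s))_v$ and integrate:
$$\int\Big|\nabla\sum_v\xi_vL_v\Big|^2dp\le B^2\sum_v\xi_v^2\int L_v^2\,dp\le\Lambda|\xi|^2. \qquad ∎$$

**Proposition 7.** *Let $F=Pf$, with $f>0$ in (9). For every $x$,*
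$$\sum_v(F(v)-F(x))^2\le2\Lambda\operatorname{Var}_{P(x,\cdot)}f,\tag{8}$$
$$\sum_v(F(x)-F(v))_+\log\frac{F(x)}{F(v)}\le K\operatorname{Ent}_{P(x,\cdot)}f.\tag{9}$$

*Proof.* Put $g=f\circ\Phi$ and $S_\xi=\sum_v\xi_vL_v$. By (2), $F(v)=\int gL_v\,dp$, and the law of $g$ under $p$ is the law of $f$ under $P(x,\cdot)$.

By (4) and (7),
$$\sum_v\xi_v(F(v)-F(x))=\operatorname{Cov}_p(g,S_\xi)\le\sqrt{2\Lambda\operatorname{Var}_pg}\;|\xi|.$$
Taking the supremum over unit vectors $\xi$ proves (8).

For (9), let $\rho=g\,p/F(x)$. Define
$$H=\mathrm{KL}(\rho\,\|\,p)=\frac{\operatorname{Ent}_{P(x,\cdot)}f}{F(x)},\qquad z_v=\frac{F(v)}{F(x)}=\int L_v\,d\rho,\qquad t_v=(1-z_v)_+ .$$
We must show that $\sum_vt_v\log(1/z_v)\le KH$.

By (4) there is a coupling of $s\sim p$ and $s'\sim\rho$ with $\mathbb E|s-s'|^2\le4H$. Since all $t_v\ge0$, the function $S_t$ is convex. Hence
$$|t|^2=\sum_vt_v(1-z_v)=\mathbb E[S_t(s)-S_t(s')]\le\mathbb E\langle\nabla S_t(s),s-s'\rangle\le\sqrt\Lambda\,|t|\cdot2\sqrt H .$$
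Convexity lets us evaluate the gradient under $p$, where (7) applies. We conclude that $|t|^2\le4\Lambda H$.

Next put $d_v=\mathbb E[\log L_v(s)-\log L_v(s')]$. By (7), the function $\sum_vd_v\log L_v$ is $B|d|$-Lipschitz. So $|d|^2\le2B|d|\sqrt H$, and $|d|^2\le4\Lambda H$.

If $0<t_v\le\frac12$, then $\log(1/z_v)\le2t_v$. If $t_v>\frac12$, then Jensen's inequality and Lemma 6 give
$$\log(1/z_v)\le-\int\log L_v\,d\rho\le2q^2\sigma^2+d_v\le4q^2\sigma^2t_v+|d_v|.$$
Consequently
$$\sum_vt_v\log(1/z_v)\le(2+4q^2\sigma^2)|t|^2+|t||d|\le KH. \qquad ∎$$

### 3.4 Conclusion of the proof

If $v$ differs from $x$ at site $i$, put $w(x,v)=P_i(x,v)\le1$. By reversibility,
$$\mathcal E(F,F)=\tfrac12\sum_x\pi(x)\sum_vw(x,v)(F(v)-F(x))^2,$$
$$\mathcal E(F,\log F)=\sum_x\pi(x)\sum_vw(x,v)(F(x)-F(v))_+\log\frac{F(x)}{F(v)}.$$
Average (8) and (9) over $x\sim\pi$ and use $\pi P=\pi$. This gives
$$\gamma\operatorname{Var}_\pi Pf\le\mathcal E(Pf,Pf)\le K(\operatorname{Var}_\pi f-\operatorname{Var}_\pi Pf),$$
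$$\alpha\operatorname{Ent}_\pi Pf\le\mathcal E(Pf,\log Pf)\le K(\operatorname{Ent}_\pi f-\operatorname{Ent}_\pi Pf).$$

The first line is the variance contraction. The adjoint $P^*$ is the sweep in reverse order, whose triangular matrix is $T^\top$. So the second line holds for $P^*$ with the same $K$. Since $\nu P$ has density $P^*(d\nu/d\pi)$, the KL contraction follows for positive densities, and by continuity for all $\nu$.

Finally, (5) and Pinsker's inequality give
$$\|P^{t+1}(x,\cdot)-\pi\|_{\rm TV}^2\le\tfrac14q^2\tau^2n\,e^{-t/(1+K/\alpha)},$$
which implies the mixing time bound. ∎

## 4. Proof of Corollary 2

Write $A^{\rm up}$ and $A^{\rm lo}$ for the strictly upper and strictly lower triangular parts of a matrix $A$. For an Ising model, $J_{ij}(a,a')=A_{ij}aa'$. Hence $\tau=2\|A^{\rm up}\|$ and $\sigma\le\|A\|\le\tau$.

**(a)** With probability $1-o(1)$, the constant $\alpha$ is bounded below, uniformly in $n$ and over the stated fields. This is due to Wang [22] for $\beta<1/2$, and to Paliy and Sohn [14] for large fields. It therefore suffices to show that $\|A^{\rm up}\|\le C\beta$ for all orders simultaneously.

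Let $I,I'$ be disjoint sets of size at most $k$. The submatrix $A_{I,I'}$ has independent Gaussian entries, so the standard bound on Gaussian operator norms gives
$$\mathbb P\big(\|A_{I,I'}\|>\beta n^{-1/2}(2\sqrt k+t)\big)\le e^{-t^2/2}.$$
There are at most $(en/k)^{2k}$ such pairs. With $t^2=8k\log(en/k)$, the union bound for this $k$ is $(en/k)^{-2k}\le n^{-2}$. So with probability at least $1-1/n$, for all $k\le n$ and all such pairs,
$$\|A_{I,I'}\|\le5\beta\sqrt{(k/n)\log(en/k)}.$$

Now take any order. Each pair $i<j$ lies in $I\times I'$ for exactly one sibling pair $I<I'$. The blocks of a given level have disjoint rows and disjoint columns. Therefore
$$\|A^{\rm up}\|\le5\beta\sum_{r\ge0:\,2^r<n}\sqrt{(2^r/n)\log(en/2^r)}\le C\beta .$$

**(b)** By [2], $\alpha\ge c(1-\delta)$. Since $A$ has trace zero, $\|A\|\le\delta$. Hence $\sigma\le1$, and Lemma 5 gives $\tau\le2\ell_n$.

**(c)** Here $\sigma\le w$, and $\tau\le qw$ by the Schur test. ∎

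## 5. Proof of Theorem 3

We use two standard facts.

* A $\mu$-strongly log-concave law $\rho'$ satisfies the Talagrand and log-Sobolev inequalities [4, 17]:
$$\frac\mu2W_2(\rho,\rho')^2\le\mathrm{KL}(\rho\,\|\,\rho')\le\frac1{2\mu}\int|\nabla\log(\rho/\rho')|^2d\rho.$$
* Entropy lies above its Wasserstein tangents [1, §10.1.1 and Theorem 10.4.6]. Precisely, let $\rho,\rho'$ be densities with finite second moment and finite entropy. Suppose that $\rho\in W^{1,1}$ and $\nabla\log\rho\in L^2(\rho)$, and let $R$ be the optimal map from $\rho$ to $\rho'$. Then
$$\int\rho'\log\rho'\ge\int\rho\log\rho+\int\langle\nabla\log\rho(y),R(y)-y\rangle\rho(y)\,dy.\tag{10}$$

Optimal maps below are chosen measurably in the conditioning variables [11, Corollary 5.22].

Normalize $U$ so that $\pi=e^{-U}$. Put $\nu_i=\nu P_1\cdots P_i$ and $H_i=\mathrm{KL}(\nu_i\,\|\,\pi)$. We may assume $H_0<\infty$. Then every $\nu_i$ has a density, finite second moment and finite entropy.

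**Step 1: a coupling with small displacement.** By the chain rule,
$$H_{i-1}-H_i=\mathbb E_{z\sim\nu_{i-1}}\mathrm{KL}\big(\nu_{i-1}(\cdot\mid z_{-i})\,\|\,\pi(\cdot\mid z_{-i})\big).$$
Start from $Z^0=X\sim\nu$. Obtain $Z^i$ from $Z^{i-1}$ by moving block $i$ along the optimal map between these two conditional laws. Then $Z^i\sim\nu_i$. With $Y=Z^n$, we have $Z^i=(Y_{\le i},X_{>i})$. Talagrand's inequality gives
$$\mathbb E|X-Y|^2\le\frac2\mu(H_0-H_n).\tag{11}$$

**Step 2: conditional scores of $Y$.** Since $Z^i\sim\nu_{i-1}P_i$, the conditional density of $Y_i$ given $Y_{<i}$ is
$$\rho_i(\,\cdot\mid Y_{<i})=\mathbb E\big[\pi(\,\cdot\mid Y_{<i},X_{>i})\,\big|\,Y_{<i}\big].$$
We have $\nabla_{z_i}\pi(z_i\mid z_{-i})=-\nabla_iU(z)\,\pi(z_i\mid z_{-i})$ and $\mathbb E|\nabla U(Z^i)|^2<\infty$. By Fubini's theorem, $\rho_i(\cdot\mid Y_{<i})\in W^{1,1}$ almost surely, and
$$\nabla_{y_i}\log\rho_i(Y_i\mid Y_{<i})=-\mathbb E[\nabla_iU(Z^i)\mid Y_{\le i}].\tag{12}$$
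In particular this score is square integrable.

**Step 3: triangular transport to $\pi$.** Define $V_1,\dots,V_n$ recursively. Let $V_i$ be the image of $Y_i$ under the optimal map from $\rho_i(\cdot\mid Y_{<i})$ to $\pi(x_i\in\cdot\mid x_{<i}=V_{<i})$. Then $V_i$ is a function of $Y_{\le i}$, and $V\sim\pi$.

Apply (10) conditionally on $Y_{<i}$, take expectations, and sum over $i$ using the chain rule for entropy. Since $V_i-Y_i$ is a function of $Y_{\le i}$, the conditional expectation in (12) can be dropped. We obtain
$$\int\pi\log\pi\ge\int\nu_n\log\nu_n-\sum_i\mathbb E\langle\nabla_iU(Z^i),V_i-Y_i\rangle .$$
Strong convexity gives
$$\mathbb EU(V)\ge\mathbb EU(Y)+\mathbb E\langle\nabla U(Y),V-Y\rangle+\frac\mu2\mathbb E|V-Y|^2.$$
Add these two inequalities and put $\Delta_i=\nabla_iU(Y)-\nabla_iU(Z^i)$. The left sides sum to zero, so
$$0\ge H_n+\mathbb E\langle\Delta,V-Y\rangle+\frac\mu2\mathbb E|V-Y|^2\ge H_n-\frac1{2\mu}\mathbb E|\Delta|^2 .\tag{13}$$

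**Step 4: truncation.** The map $F=\nabla U-\frac{L+\mu}2\mathrm{id}$ is $\frac{L-\mu}2$-Lipschitz. Since $Z^i_i=Y_i$, we have $\Delta_i=F_i(Y)-F_i(Z^i)$. Combining (13), Lemma 5 and (11),
$$H_n\le\frac1{2\mu}\cdot\frac{(L-\mu)^2\ell_n^2}4\cdot\frac2\mu(H_0-H_n)=\Gamma(H_0-H_n).$$
This is the claimed contraction.

**Point starts.** By the log-Sobolev inequality,
$$\mathrm{KL}\big(\pi(\cdot\mid y_{<i},x_{>i})\,\|\,\pi(\cdot\mid y_{<i},x'_{>i})\big)\le\frac{L^2}{2\mu}|x-x'|^2.$$
The chain rule then gives $\mathrm{KL}(P(x,\cdot)\,\|\,P(x',\cdot))\le\frac{nL^2}{2\mu}|x-x'|^2$. Average over $x'\sim\pi$, using convexity of KL and $\mathbb E_\pi|x'-x^*|^2\le d/\mu$. This gives the second claim. ∎

## 6. Proof of Theorem 4

### 6.1 A slow mode for Gauss–Seidel

Let $Q$ be positive definite with constant diagonal $c_0$. One sweep of exact coordinate minimization of $v^\top Qv$ is the linear map
$$G=-(c_0I+Q^{\rm lo})^{-1}Q^{\rm up}.$$
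An update that moves a coordinate by $s$ lowers $v^\top Qv$ by $c_0s^2$. Hence for real $v$, and therefore also for complex $v$,
$$v^*Qv-(Gv)^*Q(Gv)=c_0|v-Gv|^2.\tag{14}$$

**Lemma 8.** *There is an absolute constant $C_0$ with the following property. Let $\kappa>1$, let $m$ be a multiple of $4$, and set*
$$r=\lfloor m/(8\kappa)\rfloor,\qquad S=\frac{(\kappa-1)\log r}{2\pi}.$$
*If $r,S\ge C_0$, there is a real symmetric $m\times m$ matrix $Q$ with spectrum $\{1,\kappa\}$ and constant diagonal, for which $G$ has an eigenvalue $\lambda$ with $|\lambda|^2\ge1-20/S^2$.*

*Proof.* Let $\omega=e^{2\pi\mathrm i/m}$ and $\mathcal A=\{\pm(m/4+j):1\le j\le r\}\subset\mathbb Z_m$. Define the circulant matrix $Q_{ab}=c_{a-b}$ by
$$c_t=\mathbf 1_{t\equiv0\ (\mathrm{mod}\ m)}+\frac{\kappa-1}m\sum_{k\in\mathcal A}\omega^{kt}.$$
It is real and symmetric, its spectrum is $\{1,\kappa\}$, and $c_0=1+2r(\kappa-1)/m\le5/4$.

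Suppose that $\zeta\neq0$ satisfies $\sum_{t=0}^{m-1}c_t\zeta^{-t}=0$. Then for each $a\in[m]$,
$$\sum_{b\le a}Q_{ab}\zeta^{m+b}+\sum_{b>a}Q_{ab}\zeta^b=\zeta^{m+a}\sum_{t=0}^{m-1}c_t\zeta^{-t}=0 .$$
So $v=(\zeta^a)_{a=1}^m$ satisfies $Gv=\zeta^mv$.

We look for a root of the form $\zeta=\mathrm ie^{w/m}$ with $|w|\le1$. Then $\zeta^m=e^w$. Summing geometric series gives
$$\psi(w):=\sum_{t=0}^{m-1}c_t\zeta^{-t}=1+(1-e^{-w})g(w),$$
where
$$g(w)=\frac{\kappa-1}m\sum_{j=1}^r\Big(\frac1{1-e^{(2\pi\mathrm ij-w)/m}}+\frac1{1+e^{-(2\pi\mathrm ij+w)/m}}\Big).$$
The exponents here have modulus at most $\pi/4+1/m\le1$. For $0<|z|\le1$ we have $(1-e^z)^{-1}=-1/z+O(1)$ and $(1+e^z)^{-1}=O(1)$. So, uniformly in $|w|\le1$ and with absolute implied constants,
$$g(w)=(\kappa-1)\Big(\sum_{j=1}^r\frac1{w-2\pi\mathrm ij}+O(1)\Big)=\mathrm iS\Big(1+O\Big(\frac1{\log r}\Big)\Big).$$

On the circle $|w|=2/S$, and for $C_0$ large enough, it follows that
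$$|\psi(w)-(1+\mathrm iSw)|=O\Big(\frac1S+\frac1{\log r}\Big)<1\le|1+\mathrm iSw| .$$
By Rouché's theorem, $\psi$ has a zero with $|w|<2/S$. The corresponding eigenvalue $\lambda=e^w$ satisfies $|1-\lambda|\le4/S$. Since $Q\succeq I$, identity (14) gives
$$1-|\lambda|^2\le c_0|1-\lambda|^2\le20/S^2. \qquad ∎$$

### 6.2 The Gaussian lower bound

Take $m=4\lfloor n/4\rfloor$ and $\pi=N(0,Q^{-1})$. Pad with at most three independent standard Gaussian coordinates, started in equilibrium. For $2\le\kappa\le\sqrt n$ and large $n$, Lemma 8 applies with $S\ge c\kappa\log n$.

A sweep maps $x$ to $Gx$ plus independent centred Gaussian noise, and it preserves $\pi$. So $\nu=N(a,Q^{-1})$ gives
$$\nu P^t=N(G^ta,Q^{-1}),\qquad \mathrm{KL}(\nu P^t\,\|\,\pi)=\tfrac12(G^ta)^\top Q\,G^ta.$$
The operator norm of $G^t$ in the $Q$-inner product is at least $|\lambda|^t$. This proves part (b). ∎

### 6.3 The Ising lower bound

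**The model.** We may assume $\delta\le1/2$. Set
$$\kappa=1+\delta,\qquad m=4\lfloor n^{1/100}\rfloor,\qquad N=\lfloor n/m\rfloor.$$
For large $n$, Lemma 8 applies with $S\asymp\delta\log n$. Let $M=I-Q/c_0$. Since $1\le c_0\le\kappa$, the matrix $M$ has zero diagonal, spectral width at most $\delta$, and $\|M\|\le\delta$. Also $G=(I-M^{\rm lo})^{-1}M^{\rm up}$.

Divide the first $mN$ spins into $m$ consecutive groups of size $N$. Put $A_{ij}=M_{ab}/N$ when $i$ is in group $a$ and $j$ is in group $b$. The remaining spins do not interact, and $h=0$. The nonzero eigenvalues of $A$ are those of $M$, so the spectral width of $A$ is at most $\delta$.

Let $z\in[-1,1]^m$ be the vector of group averages. Then $\frac12x^\top Ax=\frac N2z^\top Mz$.

**At equilibrium, $z$ is small.** Let $\mathbb E_0$ denote expectation under uniform spins. Jensen's inequality gives $\mathbb E_0e^{Nz^\top Mz/2}\ge1$. Under $\mathbb E_0$, the variables $\sqrt Nz_a$ are independent and $1$-subgaussian, so $\mathbb E_0e^{3N|z|^2/8}\le2^m$. Since $\|M\|\le1/2$,
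$$\pi(|z|\ge N^{-1/3})\le\mathbb E_0\big[e^{N|z|^2/4}\,\mathbf 1_{N|z|^2\ge N^{1/3}}\big]\le2^me^{-N^{1/3}/8}=o(1).\tag{15}$$

**The initial state.** Put $t_*=\lfloor S^2\log N/400\rfloor$. For large $n$ we have $c\delta^2\log^3n\le t_*\le m$, and
$$\|G^{t_*}\|\ge|\lambda|^{t_*}\ge e^{-20t_*/S^2}\ge N^{-1/20}.$$
Choose a real unit vector $u$ with $|G^{t_*}u|\ge N^{-1/20}$. Choose an initial configuration whose group averages $z_0$ satisfy $|z_0-N^{-1/4}u|\le2\sqrt m/N$. In particular, $|z_0|\le2N^{-1/4}$.

**Linearization.** Let $z_t$ be the vector of group averages after $t$ sweeps. During sweep $t$, given the past, the spins of group $a$ are independent with mean $\tanh\eta_{t,a}$, where
$$\eta_t=M^{\rm lo}z_t+M^{\rm up}z_{t-1}.$$
Define the errors $e_t=z_t-\eta_t$. Solving the recursion gives
$$z_t=G^tz_0+\sum_{s=1}^tG^{t-s}(I-M^{\rm lo})^{-1}e_s.\tag{16}$$

By (14), $\|G^t\|\le\sqrt\kappa\le3/2$ for all $t$. Moreover,
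$$\langle v,(I-M^{\rm lo})v\rangle=|v|^2-\tfrac12v^\top Mv\ge\tfrac34|v|^2,$$
so $\|(I-M^{\rm lo})^{-1}\|\le4/3$. Consequently, if $t\le t_*$ and all $|e_{s,a}|\le2N^{-2/5}$, then the sum in (16) has norm at most
$$4m^{3/2}N^{-2/5}\le N^{-1/3}.\tag{17}$$

By Hoeffding's inequality, with probability at least $1-2m^2e^{-N^{1/5}/2}$,
$$|z_{t,a}-\tanh\eta_{t,a}|\le N^{-2/5}\qquad\text{for all }1\le t\le t_*,\ a\le m.$$
On this event we prove $|e_{t,a}|\le2N^{-2/5}$ by induction over the group updates, in chronological order.

Suppose the bound holds for all updates before $(t,a)$. The averages produced so far agree with those given by (16) when the current and all later errors are set to zero. By (17), each has absolute value at most $3N^{-1/4}+N^{-1/3}\le4N^{-1/4}$. Each row of $M$ has $\ell^1$ norm at most $\sqrt m/2$, so $|\eta_{t,a}|\le2\sqrt m\,N^{-1/4}$. Therefore
$$|\tanh\eta_{t,a}-\eta_{t,a}|\le|\eta_{t,a}|^3\le8m^{3/2}N^{-3/4}\le N^{-2/5}.$$
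This completes the induction.

**Conclusion.** By (16) and (17), with probability $1-o(1)$,
$$|z_{t_*}|\ge N^{-1/4-1/20}-3\sqrt m/N-N^{-1/3}\ge N^{-1/3}.$$
Comparing with (15), the total variation distance to $\pi$ after $t_*$ sweeps is $1-o(1)$. This proves part (a). ∎

## 7. Scope

Theorem 1 covers finite pairwise interactions, and its constant grows exponentially in $\sigma^2$. It does not treat hard constraints, which [5] handles at bounded degree. It transfers spectral gaps and modified log-Sobolev inequalities, rather than comparing total variation mixing times directly. In particular, the Levin–Peres question for ferromagnets on arbitrary graphs at all temperatures is not decided here.
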